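\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}

\title[Local uniqueness in the Plateau problem]{Local uniqueness in the Plateau problem at Simons cone singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a singular area-minimizing hypersurface whose singularities are modelled on the Simons cone $C(S^p\times S^p)$ is isolated among all minimal hypersurfaces with the same boundary. No nondegeneracy is assumed, and the ambient metric is only required to be smooth. In this generality the statement is false for regular hypersurfaces. As a consequence, the finiteness theorem for the Plateau problem in $\R^{n+1}$, known for $n\leq 6$, extends to solutions with such singularities.
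\end{abstract}

\maketitle

\section{Introduction}

A given boundary can span several surfaces of least area, and it is an old question whether it can span infinitely many. By compactness this amounts to asking whether the solutions of Plateau's problem are locally unique. Tomi~\cite{Tomi} proved finiteness for least area disks spanning an analytic curve in $\R^3$. Hardt-Simon~\cite{HS79} proved it for oriented area-minimizing surfaces in $\R^3$, and Morgan~\cite{Morgan} for area-minimizing hypersurfaces in $\R^{n+1}$ with $n\leq 6$. These proofs apply the analytic implicit function theorem at a limit of solutions, so they need that limit to be free of singularities. For disks spanning smooth curves the remaining singularities, the boundary branch points, were recently excluded by Gao~\cite{Gao}. For hypersurfaces with $n\geq 7$ singularities do occur, and the question is open.

Two kinds of results are known in the singular setting. Nandakumaran and Sz\'ekelyhidi~\cite{NS} proved uniqueness for all boundaries close to the link of a minimizing quadratic cone, and they point to local uniqueness of general solutions as the problem behind their theorem. Wang~\cite{Wang}, extending work of Smale~\cite{Smale}, proved local uniqueness for closed stable hypersurfaces with strictly minimizing regular tangent cones, assuming that they are nondegenerate. Both arguments rest on the absence of a suitable Jacobi field. They do not reach the degenerate case, which is the one that has to be understood in order to prove finiteness.

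In this paper we treat the degenerate case when the singularities are modelled on the Simons cone $C(S^p\times S^p)\subset\R^{2p+2}$, $p\geq 3$. Our main result is the following. The precise definitions are in Section~\ref{sec:defs}.

\begin{theorem}\label{thm:main}
Let $M$ be a compact connected area-minimizing hypersurface in a smooth Riemannian manifold, with smooth, possibly empty, boundary $\Gamma$. Suppose that $M$ has at least one singular point, and that it has a Simons cone as tangent cone at each singular point. Then $M$ is locally unique among all minimal hypersurfaces with boundary $\Gamma$.
\end{theorem}

The competitors here are arbitrary stationary varifolds. The hypothesis that $M$ is singular cannot be dropped, as the slices of a Riemannian product show. Thus it is the singularity that forces uniqueness. In Euclidean space, combining the theorem with Tomi's argument gives the following.

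\begin{theorem}\label{thm:finite}
Let $\Gamma\subset\R^{n+1}$ be a smooth, closed, connected, oriented submanifold of dimension $n-1$. Suppose that every singular point of every area-minimizing hypersurface with boundary $\Gamma$ has a Simons cone as tangent cone. Then $\Gamma$ bounds only finitely many area-minimizing hypersurfaces.
\end{theorem}

In the first singular dimension the only known singular minimizing hypercones are $C(S^3\times S^3)$ and $C(S^2\times S^4)$, and we can say more.

\begin{theorem}\label{thm:eight}
Let $M$ be a hypersurface with quadratic singularities in a smooth Riemannian $8$-manifold.
\begin{enumerate}
\item If $M$ is stable and all of its singularities are modelled on $C(S^3\times S^3)$, then $M$ is locally unique.
\item If $M$ is area-minimizing and has a single singular point, modelled on $C(S^2\times S^4)$, then $M$ is nondegenerate and locally unique.
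\end{enumerate}
For $n=7$, Theorem~\ref{thm:finite} remains true if minimizers as in (2) are also allowed.
\end{theorem}

Let us describe the proof. If $M$ is degenerate, then it carries a positive Jacobi field $\phi$, and we try to deform $M$ in the direction $t\phi$. Near each singular point the deformation has to look like a small copy of a Hardt-Simon surface. At infinity such a surface is the graph over the cone of a function
\[
r^{\gamma}+\dots+b\,r^{\gamma^-}+\dots,
\]
where $r^\gamma$ and $r^{\gamma^-}$ are the two radial Jacobi fields. Seen from $M$, the term $br^{\gamma^-}$ is a point source of strength comparable to $bt^\rho$, where $\rho=(1-\gamma^-)/(1-\gamma)$. All the larger contributions to the obstruction are integer powers of $t$, while $\rho$ is never an integer. So if $b\neq0$, then the obstruction cannot vanish, whatever the global geometry of $M$ may be. There are two steps.
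\begin{itemize}
\item In Section~\ref{sec:b} we prove that $b\neq 0$ for the Simons cone in every dimension. Here $b$ is a connection coefficient of a nonlinear ODE, and for large $p$ it is preceded by about $p$ other terms. We detect it through the signs of the derivatives of the solution up to order about $p/2$.
\item In Section~\ref{sec:barriers} we use $b$ to foliate each side of $M$ by hypersurfaces whose mean curvature has a strict sign. Minimality of $M$ determines the sign, and the maximum principle completes the proof.
\end{itemize}
The idea that $b$ produces a fractional order term in the area is due to Sz\'ekelyhidi~\cite{Sz}. He showed that $b<0$ for $C(S^3\times S^3)$, and used this to prove uniqueness of the tangent cone $C(S^3\times S^3)\times\R$. Firester-Tsiamis-Wang~\cite{FTW} carried out the analogous program for $C(S^2\times S^4)$. Barriers built from Hardt-Simon surfaces appear in \cite{Smale,Wang}. To our knowledge the nonvanishing of $b$ for $p\geq4$, and local uniqueness without nondegeneracy, are new.

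We do not settle local uniqueness for arbitrary singularities. For general quadratic singularities Theorem~\ref{thm:general} gives local uniqueness unless an explicit weighted sum of the coefficients $b$ vanishes. Such a cancellation is conceivable, since the two sides of $C(S^2\times S^4)$ have coefficients of opposite signs. Other cones, and non-isolated singularities, are not covered by our argument. Even in $\R^8$ the classification of minimizing cones is an open problem (see \cite{CMSW}).

\section{Notation and Preliminaries}

\subsection{Minimal hypersurfaces}\label{sec:defs}
Let $N$ be a smooth Riemannian manifold of dimension $n+1$, and let $\Gamma\subset N$ be a smooth closed submanifold of dimension $n-1$, possibly empty. As in \cite{NS}, a \emph{minimal hypersurface with boundary $\Gamma$} is a compactly supported integral $n$-varifold that is stationary in $N\setminus\Gamma$ and has density $\frac12$ at each point of $\Gamma$.

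\begin{definition}
Such an $M$ is \emph{locally unique} if every sequence of minimal hypersurfaces with boundary $\Gamma$, supported in a fixed compact set and converging to $M$ as varifolds, is eventually equal to $M$.

We say that $M$ \emph{has quadratic singularities} if there are points $z_1,\dots,z_m\notin\Gamma$, with $m\geq1$, such that the following hold. Away from the $z_i$, $M$ is a smooth, connected, two-sided, embedded hypersurface with boundary $\Gamma$ and multiplicity one. At each $z_i$ it has a minimizing quadratic cone $\C_i$, with multiplicity one, as a tangent cone.
\end{definition}

In Theorem~\ref{thm:main} it is understood that $M$ has quadratic singularities in this sense. Of the area-minimizing property we only use stability, and that no nearby homologous hypersurface with boundary $\Gamma$ has smaller area. We often write $M$ for its regular part.

For a hypersurface with unit normal $\nu$ we let $H=\langle\vec H,\nu\rangle$, so that the first variation of area with normal speed $f$ is $-\int Hf$. We write $\cM(u)$ for the mean curvature of the normal graph of $u$ over $M$. Its linearization at $u=0$ is
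\[
\cL=\Delta+|A|^2+\mathrm{Ric}(\nu,\nu).
\]
Our notation $f=O(r^\beta)$ always includes the bounds $|\nabla^kf|\leq C_kr^{\beta-k}$ for all $k$.

\subsection{Quadratic cones and the Hardt-Simon surfaces}
Let
\[
\C=\{(x,y)\in\R^{p+1}\times\R^{q+1}: q|x|^2=p|y|^2\},\qquad n=p+q+1.
\]
We assume that $\C$ is minimizing, that is $n\geq7$ and $\{p,q\}\neq\{1,5\}$. On $\C$ we have
\begin{equation}\label{eq:LC}
\cL_\C\, r^\beta=(\beta-\gamma)(\beta-\gamma^-)\,r^{\beta-2},
\end{equation}
where $\gamma>\gamma^-$ are the roots of $\beta^2+(n-2)\beta+n-1$. There are no other indicial roots in $[\gamma^-,0)$, see \cite{SS}. Set
\[
a=1-\gamma,\qquad \rho=\frac{1-\gamma^-}{a},\qquad J=\lfloor\rho\rfloor .
\]
These numbers depend only on $n$. The roots of $s^2-ns+2(n-1)$ are $a$ and $a\rho$, and $2<a\leq3$. For $n=7$ we have $a=3$ and $\rho=4/3$. For $n\geq8$ the discriminant $(n-4)^2-8$ is not a square, so $\rho=n/a-1$ is irrational. In every case
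\[
1\leq J<\rho<J+1 .
\]

By Hardt-Simon~\cite{HS85}, the region $q|x|^2<p|y|^2$ contains a smooth minimizing hypersurface $S$, unique up to scaling and therefore invariant under $O(p+1)\times O(q+1)$. We orient $S$ by the normal pointing away from $\C$. If $X$ is the position vector, then $\phi_S=X\cdot\nu$ is a positive Jacobi field on $S$. Outside a compact set $S$ is the graph over $\C$ of a function $u(r)>0$. Since $\C$ is strictly minimizing \cite[Remark 3.3]{HS85}, we can scale $S$ so that $u=r^\gamma(1+o(1))$.

The function $u/r$ satisfies an analytic autonomous second order ODE in $\log r$. Its linearization at $0$ has exponents $-a$ and $-a\rho$, which are nonresonant because $\rho>1$ is not an integer. Poincar\'e's linearization theorem \cite[\S24]{Arnold} therefore gives
\begin{equation}\label{eq:F}
u(r)=r\,F(r^{-a},\,b\,r^{-a\rho}),\qquad F(\xi_1,\xi_2)=\xi_1+\xi_2+\text{higher order terms},
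\end{equation}
with $F$ analytic near $0$. This defines the constant $b=b(p,q)$. The corresponding constant for the other side of $\C$ is $b(q,p)$. For small $\epsilon>0$ we get
\begin{equation}\label{eq:expansion}
u=\sum_{j=1}^Je_j\,r^{1-ja}+b\,r^{\gamma^-}+O(r^{\gamma^--2\epsilon}),\qquad e_1=1.
\end{equation}

\subsection{The Jacobi operator of $M$}
Suppose that $M$ is stable and has quadratic singularities. Quadratic cones are integrable \cite{SS}. So, by Allard-Almgren~\cite{AA} and Simon~\cite{Simon} (see also Edelen-Spolaor~\cite{ES}), in normal coordinates at $z_i$ the hypersurface $M$ is the graph over $\C_i$ of a function that is $O(r^{1+2\epsilon})$, for some $\epsilon>0$. We use these graphs to identify $M$ with $\C_i$ near $z_i$, and we extend $r$ to a smooth positive function on $M$. From now on $\epsilon$ is fixed, and small enough that \eqref{eq:expansion} holds and
\[
2\epsilon<\min\{1,\ \gamma-\gamma^-,\ a(J+1-\rho)\}.
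\]
We can write
\begin{equation}\label{eq:calF}
\cM(u)=r^{-1}\mathcal F(z,\,u/r,\,\nabla u,\,r\nabla^2u),\qquad z\in M,
\end{equation}
where $\mathcal F$ is smooth, with uniform scale invariant bounds, as long as its last three arguments are small. Near $z_i$ it differs from the corresponding function for $\C_i$ by $O(r^{2\epsilon})$. In particular $\cL r^\beta=\cL_{\C_i}r^\beta+O(r^{\beta-2+2\epsilon})$.

We use the standard linear theory on manifolds with conical singularities (see Lockhart-McOwen~\cite{LM}, Marshall~\cite{Marshall}, and \cite{CHS,Wang} for this operator). For $\beta\in(\gamma^-,\gamma)$ the map $\cL:C^{2,\alpha}_\beta\to C^{0,\alpha}_{\beta-2}$ of weighted H\"older spaces, with Dirichlet conditions on $\Gamma$, is Fredholm of index zero. Its kernel does not depend on $\beta$, and its image is the $L^2$-annihilator of the kernel. If $u\in C^{2,\alpha}_\beta$ and $\cL u=0$ near $z_i$, then $u=cr^\gamma+O(r^{\gamma+\epsilon})$ there, for some constant $c$. We call $M$ \emph{nondegenerate} if the kernel is trivial.

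Fix a smooth function $\chi\geq0$, not identically zero, with compact support in the regular part of $M\setminus\Gamma$.

\begin{lemma}\label{lem:linear}
\begin{enumerate}
\item There is a function $\phi$, positive on $M\setminus\Gamma$ and vanishing on $\Gamma$ with nonzero normal derivative, such that $\cL\phi=-h_1\chi$. Here $h_1=1$ if $M$ is nondegenerate, and $h_1=0$ otherwise. Near $z_i$ we have $\phi=c_ir^\gamma+O(r^{\gamma+\epsilon})$ with $c_i>0$.
\item If $f=O(r^{\beta-2})$ with $\beta\in(\gamma^-,\gamma)$, then there are $u=O(r^\beta)$ vanishing on $\Gamma$ and $h\in\R$ such that $\cL u=f-h\chi$. If $M$ is nondegenerate we can take $h=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Hardy's inequality, stability extends to give $Q(w)\geq0$ for all $w\in W^{1,2}_0$, where $Q$ is the quadratic form of $-\cL$. Elements of the kernel lie in this space since $\gamma>\frac{2-n}{2}$. If $\phi\neq0$ is in the kernel, then $Q(|\phi|)=0$, so $|\phi|$ is a weak solution. By the strong maximum principle $\phi$ has a strict sign, and so the kernel is one-dimensional. If the kernel is trivial, we solve $\cL\phi=-\chi$. The negative part $\phi_-$ satisfies $Q(\phi_-)=-\int\chi\phi_-\leq0$, so it lies in the kernel and vanishes. Again $\phi>0$. The Hopf lemma gives the statement along $\Gamma$.

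Near $z_i$, \eqref{eq:LC} shows that $r^\gamma+r^{\gamma+\epsilon}$ is a subsolution of $\cL$, and that $r^{(2-n)/2}$ is a positive strict supersolution. Since $r^\gamma=o(r^{(2-n)/2})$, the comparison principle applies on a small punctured ball. It gives $\phi\geq c(r^\gamma+r^{\gamma+\epsilon})$ with $c>0$, so $c_i>0$. Part (2) follows from the Fredholm alternative, since $\int\chi\phi>0$.
\end{proof}

\section{The coefficient $b$}\label{sec:b}

\subsection{The Simons cones}
The main result of this section is the following.

\begin{prop}\label{prop:b}
For every $p\geq3$ we have $b(p,p)\neq0$.
\end{prop}

Here $n=2p+1$ is odd. Consider the profile curve of $S$ in the $(|x|,|y|)$ quadrant. Let $\vartheta\in(0,\pi/4]$ be its polar angle measured from the cone, and let $\psi$ be the angle between the curve and the radial direction. Since $S$ is star-shaped we can use $\vartheta$ as a parameter, and the minimal surface equation reads
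\begin{equation}\label{eq:psi}
\frac{d\psi}{d\vartheta}=n-(n-1)\tan2\vartheta\,\cot\psi .
\end{equation}
We have $\psi(\pi/4)=\pi/2$, and $\psi/\vartheta\to a$ as $\vartheta\to0$. In terms of
\[
s=\cos^22\vartheta,\qquad \kappa=1-\tan2\vartheta\,\cot\psi,
\]
the equation becomes
\begin{equation}\label{eq:kappa}
4s(1-s)\kappa'=1-(n+1)\kappa+sR(\kappa),
\end{equation}
where $R(\kappa)=(2\kappa-\kappa^2)(1+(n-1)\kappa)$. The profile is smooth and even across the axis $s=0$, so $\kappa$ is smooth on $[0,1)$. Its boundary values are
\[
\kappa(0)=\frac1{n+1},\qquad \kappa_*:=\kappa(1)=1-\frac2a=\frac{1}{n-1-a}\leq\frac13 .
\]
From $(n-1)\kappa_*^2-(n-2)\kappa_*+1=0$ we get
\begin{equation}\label{eq:Rstar}
R(\kappa_*)=(a+2)\kappa_*,\qquad R'(\kappa_*)=5+n\kappa_*>6 .
\end{equation}

Write $\kappa_j=\kappa^{(j)}/j!$ for $j\geq1$. With all indices at least $1$, let
\[
P_j=\sum_{i+l=j}\kappa_i\kappa_l,\qquad T_j=\sum_{i+l=j}P_i\kappa_l,\qquad G_j=R_2P_j-(n-1)T_j,
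\]
where $R_2=R''(\kappa)/2=2n-3-3(n-1)\kappa$. Empty sums are zero. Below, $R$ and $R'$ are evaluated at $\kappa(s)$. Differentiating \eqref{eq:kappa} $j$ times gives
\begin{equation}\label{eq:kj}
4s(1-s)\kappa_j'+\big(4j(1-2s)+\mu\big)\kappa_j=f_j,\qquad \mu=n+1-sR',
\end{equation}
where
\[
f_1=R,\qquad f_j=\big(4(j-1)+R'\big)\kappa_{j-1}+G_{j-1}+sG_j\quad(j\geq2).
\]
We define $\sigma$ by $4\sigma=\mu(1)=2(\rho-1)>0$, and let $j_*$ be the least integer with $j_*\geq\sigma$. By \eqref{eq:Rstar} we have $4\sigma<n-5$.

We will use the following observation. Suppose that $Z$ is smooth on $[0,1)$, and that $\alpha$ is continuous with $\alpha(0)>0$. Then
\begin{equation}\label{eq:pos}
4s(1-s)Z'+\alpha Z>0\ \text{ on }[0,1)\quad\Longrightarrow\quad Z>0\ \text{ on }[0,1).
\end{equation}
Indeed $Z(0)>0$, and at a first zero of $Z$ we would have $Z'>0$.

\begin{lemma}\label{lem:signs}
For $1\leq j\leq j_*$ we have $\kappa_j>0$ and $G_j\geq0$ on $[0,1)$. If moreover $j<\sigma$, then $P_j\leq\frac{j-1}{n}\kappa_j$.
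\end{lemma}

\begin{proof}
The right hand side of \eqref{eq:kappa} is negative at $\kappa=1$, so $\kappa<1$. As long as $\kappa>0$ we have $f_1>0$, and then $\kappa_1>0$ by \eqref{eq:pos}. Thus $\kappa$ increases from $1/(n+1)$ to $\kappa_*$. On this range $R_2\geq n-2$, and $R$ and $R'$ are positive and increasing. Since $P_1=G_1=0$, the case $j=1$ is proved.

Let $2\leq j\leq j_*$, and suppose that the lemma holds for smaller indices. For $l\leq j$, symmetrizing the sum defining $T_l$ gives
\begin{equation}\label{eq:T}
T_l\leq\sum_{i+i'=l}\frac{i-1}{n}\kappa_i\kappa_{i'}\leq\frac{j-2}{2n}P_l .
\end{equation}
So $G_j\geq(R_2-j/2)P_j\geq0$. It follows that $f_j>0$, and $\kappa_j>0$ by \eqref{eq:pos}.

It remains to bound $P_j$ when $j<\sigma$. In this case $4j<n-5$ with $n$ odd, so $n\geq4j+7\geq15$. This implies $a\leq2.2$. From \eqref{eq:Rstar} and $R'(\frac1{n+1})>6-\frac{13}{n+1}$ we obtain
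\begin{equation}\label{eq:numbers}
5<R'\leq7,\qquad 2nR\leq11,\qquad n-6\leq\mu\leq n+1 .
\end{equation}

We first claim that $w=\kappa_j/\kappa_{j-1}$ satisfies
\begin{equation}\label{eq:ratio}
w>w_0:=\frac{4j+1}{4j+n+1}.
\end{equation}
Since $\kappa_{j-1}'=j\kappa_j$ and $f_j>(4j+1)\kappa_{j-1}$, we have
\[
4s(1-s)w'>4j+1-(4j+n+1)w+4js\big(2w-(1-s)w^2\big).
\]
This shows that $w(0)>w_0$, and that $w'>0$ wherever $w=w_0$. The claim follows.

Now let $\theta=(j-1)/n$ and $Z=\theta\kappa_j-P_j$. By \eqref{eq:kj} and the product rule,
\begin{align*}
4s(1-s)Z'+\big(4j(1-2s)+2\mu\big)Z&=E,\\
E&:=\theta f_j+\theta\mu\kappa_j-2\sum_{i+l=j}f_i\kappa_l .
\end{align*}
Using $G_i\leq R_2P_i$, and symmetrizing as before,
\[
2\sum_{i+l=j}f_i\kappa_l\leq2R\kappa_{j-1}+\big(4(j-1)+2R'\big)P_{j-1}+2R_2(T_{j-1}+sT_j).
\]
For $l\in\{j-1,j\}$ the terms involving $R_2$ have a favorable sum. More precisely, \eqref{eq:T} gives
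\[
\theta G_l-2R_2T_l\geq\frac{P_l}{n}\Big(R_2-\frac{(j-1)(j-2)}{2}\Big)\geq-\frac{j-1}{8}P_l,
\]
since $j\leq n/4$. We now substitute $P_{j-1}\leq\frac{j-2}{n}\kappa_{j-1}$ and $P_j=\theta\kappa_j-Z$, and find
\begin{multline*}
E-\frac{s(j-1)}{8}Z\geq\frac{\kappa_{j-1}}{n}\Big[4(j-1)-(j-3)R'-2nR-\frac{(j-1)(j-2)}{8}\Big]\\
+\theta\Big(\mu-\frac{j}{8}\Big)\kappa_j .
\end{multline*}
By \eqref{eq:numbers}, \eqref{eq:ratio} and $n\geq4j+7$,
\[
\Big(\mu-\frac j8\Big)\frac{\kappa_j}{\kappa_{j-1}}\geq\frac{(31j/8+1)(4j+1)}{8j+8}\geq\frac{3j}{2}.
\]
Therefore
\[
E-\frac{s(j-1)}{8}Z\geq\frac{\kappa_{j-1}}{n}\Big[4(j-1)-(j-3)R'-11+\frac{(j-1)(11j+2)}{8}\Big].
\]
For $j=2$ the bracket equals $R'-4>0$. For $j\geq3$ it is at least $6-3j+(j-1)(11j+2)/8>0$. So $Z>0$ by \eqref{eq:pos}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:b}]
Suppose that $b=0$. By \eqref{eq:F}, both $\vartheta$ and $\psi$ are then analytic functions of $r^{-a}$, and so $\psi$ extends analytically in $\vartheta$ across $\vartheta=0$. Once $\psi'(0)=a$ is given, \eqref{eq:psi} determines the $j$th Taylor coefficient of $\psi$ from the preceding ones, because $j\neq\rho$. Since $-\psi(-\vartheta)$ is also a solution, $\psi$ is odd. Hence $\kappa$ is even in $\vartheta$, and is a smooth function of $s$ up to $s=1$.

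We can now evaluate \eqref{eq:kj} at $s=1$, which gives
\[
4(\sigma-j)\kappa_j(1)=f_j(1).
\]
We have $f_1(1)>0$, and Lemma~\ref{lem:signs} gives $f_j(1)\geq4(j-1)\kappa_{j-1}(1)$ for $2\leq j\leq j_*$. By induction $\kappa_j(1)>0$ for $j<j_*$, and $f_{j_*}(1)>0$. This is a contradiction, since $\sigma\leq j_*$ and $\kappa_{j_*}(1)\geq0$.
\end{proof}

\subsection{The cones in $\R^8$}
For $n=7$ we also need the signs. These coefficients were studied in \cite{Sz,FTW}. We include a short direct proof.

\begin{prop}\label{prop:b8}
We have $b(3,3)<0$, $b(4,2)<0$ and $b(2,4)>0$.
\end{prop}

\begin{proof}
Write $S$ as $|y|=Y(\xi)$ with $\xi=|x|$, so that
\[
\frac{Y''}{1+Y'^2}+\frac{pY'}{\xi}-\frac qY=0.
\]
Let $\tau=q\xi^2/(pY^2)$ and $k=pYY'/(q\xi)$. Then $\xi\,d\tau/d\xi=2\tau(1-\tau k)$, which is positive for $\xi>0$ since $S$ is star-shaped. As a function of $\tau\in[0,1)$, $k$ satisfies $k(0)=p/(p+1)$ and
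\[
2\tau(1-\tau k)k'=\Psi(\tau,k):=p-(p+1)k+\tau k^2(q+1-qk).
\]
Let $d=1-\tau$. By \eqref{eq:F} we have $d=A\xi^{-3}+B\xi^{-4}+O(\xi^{-6})$, where $A>0$ and $B$ is a positive multiple of $b$. The equation for $d\tau/d\xi$ then gives
\begin{equation}\label{eq:kasymp}
k=1-\frac d2-\frac B2\xi^{-4}+O(d^2).
\end{equation}

Suppose that $\bar k$ is smooth on $[0,1]$, with $\bar k(1)=1$, $\bar k'(1)=1/2$ and $\tau\bar k<1$ on $[0,1)$. Let
\[
e=\Psi(\tau,\bar k)-2\tau(1-\tau\bar k)\bar k'.
\]
Suppose also that $e>0$ on $(0,1)$, and that $k>\bar k$ for small $\tau>0$. Then $k>\bar k$ on $(0,1)$. Near $\tau=1$, and between $k$ and $\bar k$, the $k$-derivative of $\Psi/(2\tau(1-\tau k))$ is $-\frac{4}{3d}+O(d^{-2/3})$. So
\[
(k-\bar k)'\geq\Big(-\frac{4}{3d}-Cd^{-2/3}\Big)(k-\bar k),
\]
and $k-\bar k\geq cd^{4/3}$ with $c>0$. Comparing with \eqref{eq:kasymp} gives $b<0$. In the same way, if $e<0$ and initially $k<\bar k$, then $b>0$.

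For $q=2,3$ we take $\bar k=(1+\tau)/2$. Then $k(0)>\bar k(0)$, and
\[
e=\frac{d^2}{8}\big(26-8q+(5q-6)d-qd^2\big)>0 .
\]
For $(p,q)=(2,4)$ we take $\bar k=2/(3-\tau)$. Then $k(0)=\bar k(0)$ and $k'(0)=\frac{28}{135}<\frac29=\bar k'(0)$, while
\[
e=-\frac{2\tau(1-\tau)^2}{(3-\tau)^3}<0 .\qedhere
\]
\end{proof}

\section{Construction of barriers}\label{sec:barriers}

In this section $M$ is stable and has quadratic singularities. We fix a unit normal $\nu$. It selects one side of each $\C_i$, and we let $S_i$ be the Hardt-Simon surface on that side, with coefficients $e_{i,j}$ and $b_i$ in \eqref{eq:expansion}. With $c_i$ as in Lemma~\ref{lem:linear}, and $\Sigma_i$ the link of $\C_i$, define
\begin{equation}\label{eq:D}
D(\nu)=\sum_{i=1}^m|\Sigma_i|\,b_i\,c_i^{\rho+1}.
\end{equation}
Let $\zeta_i\geq0$ be a cutoff function equal to $1$ near $z_i$ and supported in a small ball.

\subsection{The model near a singular point}
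We first give the Hardt-Simon surface a strictly signed mean curvature, while changing $b$ only slightly.

\begin{lemma}\label{lem:model}
There is a constant $k_i$ with the following property. For every sufficiently small $\eta\neq0$ there is a complete embedded hypersurface $S_i^\eta$, on the same side of $\C_i$ as $S_i$, with $X\cdot\nu>0$ and $\eta H<0$ everywhere. Outside a compact set it is the graph over $\C_i$ of
\[
\hat u_i=\sum_{j=1}^Je_{i,j}r^{1-ja}+(b_i+k_i\eta)\,r^{\gamma^-}-\eta\,r^{\gamma^--\epsilon}.
\]
\end{lemma}

\begin{proof}
We drop the index $i$. Let $\ell\geq0$ be arc length along the profile curve of $S$, and let $A(\ell)$ be the volume of the corresponding orbit. Choose a smooth invariant function $f>0$ on $S$ that equals $\epsilon(\gamma-\gamma^-+\epsilon)r^{\gamma^--\epsilon-2}$ for large $r$. The function
\[
w(\ell)=\phi_S(\ell)\int_\ell^\infty\frac{1}{A\phi_S^2}(\ell')\int_0^{\ell'}A\phi_Sf\ d\ell''\,d\ell'
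\]
is smooth on $S$ and satisfies $\cL_Sw=-f$. Up to relative errors $O(r^{-2\epsilon})$ we have $\phi_S=ar^\gamma$, $A=|\Sigma|r^{n-1}$ and $d\ell=dr$. Since $\gamma+\gamma^-=2-n$, integrating gives
\[
w=k\,r^{\gamma^-}-r^{\gamma^--\epsilon}+O(r^{\gamma^--2\epsilon})
\]
for a constant $k$.

The graph of $\eta w$ over $S$ has mean curvature $-\eta f+O(\eta^2(1+r)^{2\gamma^--3})$. So $-H/\eta\geq f/2$ for small $\eta$. As $w=O(r^{\gamma^-})$ and $\phi_S\geq c(1+r)^\gamma$, this graph is also star-shaped and disjoint from $\C$. Outside a compact set it is the graph over $\C$ of $\hat u+O(r^{\gamma^--2\epsilon})$. We cut off the remainder on an annulus of large radius. This changes $H$ by $O(r^{\gamma^--2\epsilon-2})$, which is less than $|\eta|f/4$ if the radius is large enough. It does not affect the other properties.
\end{proof}

\subsection{The expansion away from the singular points}
Next we solve the minimal surface equation to order $J$, modulo multiples of $\chi$.

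\begin{lemma}\label{lem:formal}
There are functions $u_1=\phi,u_2,\dots,u_J$ vanishing on $\Gamma$, with
\[
u_j=c_i^{\,j}e_{i,j}r^{1-ja}+O(r^{1-ja+\epsilon})\quad\text{near }z_i,
\]
and a polynomial $h(t)=\sum_{j=1}^Jh_jt^j$, such that wherever $\omega:=t^{1/a}/r$ is small we have
\begin{equation}\label{eq:formal}
\cM\Big(\sum_{j=1}^Jt^ju_j\Big)=-h(t)\chi+O(r^{-1}\omega^{a(J+1)}).
\end{equation}
If $M$ is nondegenerate, then $h(t)=t$.
\end{lemma}

\begin{proof}
By \eqref{eq:calF}, the coefficient of $t^j$ in the Taylor expansion of the left hand side is $\cL u_j+N_j$. Here $rN_j$ is a polynomial in $u_l/r$, $\nabla u_l$ and $r\nabla^2u_l$ for $l<j$, which is homogeneous of degree $j$ when $u_l$ is given weight $l$. The function \eqref{eq:expansion} solves the minimal surface equation over $\C_i$. Comparing powers of $r$ in that equation, and using the induction hypothesis, we find that near $z_i$
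\[
N_j=-\cL\big(c_i^{\,j}e_{i,j}r^{1-ja}\big)+O(r^{-1-ja+\epsilon}).
\]
For $2\leq j\leq J$ the exponent $1-ja+\epsilon$ lies in $(\gamma^-,\gamma)$. So by Lemma~\ref{lem:linear} we can solve $\cL u_j+N_j=-h_j\chi$ with $u_j-\sum_i\zeta_ic_i^{\,j}e_{i,j}r^{1-ja}=O(r^{1-ja+\epsilon})$. Since $t^ju_j/r=O(\omega^{ja})$, Taylor's theorem gives \eqref{eq:formal}.
\end{proof}

The next term carries the point sources. We have $\cL(\zeta_ir^{\gamma^-})=O(r^{\gamma^--2+2\epsilon})$. So Lemma~\ref{lem:linear} gives a function $v$ vanishing on $\Gamma$ and a constant $B_\eta$ such that
\begin{equation}\label{eq:v}
\begin{aligned}
\cL v&=-B_\eta\chi-\eta\,r^{\gamma^--2+\epsilon},\\
v&=(b_i+k_i\eta)c_i^\rho\,r^{\gamma^-}+O(r^{\gamma^-+\epsilon})\quad\text{near }z_i .
\end{aligned}
\end{equation}
If $M$ is degenerate, we apply Green's formula to $\phi$ and $v$ on $\{r>\delta\}$ and let $\delta\to0$. This gives
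\[
\int_M\phi\,\cL v=(\gamma-\gamma^-)\sum_i|\Sigma_i|(b_i+k_i\eta)c_i^{\rho+1},
\]
and therefore
\begin{equation}\label{eq:B}
B_\eta=-\frac{(\gamma-\gamma^-)D(\nu)}{\int\chi\phi}+O(\eta).
\end{equation}

\subsection{Gluing}
Suppose that $h\not\equiv0$ or $D(\nu)\neq0$. We define a sign $\varsigma(\nu)=\pm1$ as follows. If $h\not\equiv0$, it is the sign of the first nonzero coefficient of $h$. If $h\equiv0$, it is the sign of $-D(\nu)$.

\begin{prop}\label{prop:barrier}
Under this assumption there is a smooth family $M_t$, $0<t\leq t_0$, of smooth compact hypersurfaces with boundary $\Gamma$, such that:
\begin{enumerate}
\item $M_t$ and $M$ together bound a compact region $K_t$ on the side of $M$ given by $\nu$. Near $\Gamma$, $M_t$ is the graph of a function with positive inward derivative along $\Gamma$.
\item With respect to the outward normal of $K_t$, the family has positive normal speed away from $\Gamma$, and $\varsigma(\nu)H<0$.
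\item As $t\to0$, the regions $K_t$ decrease to $M$ and the area of $M_t$ tends to that of $M$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix a small $\eta$ with sign $\varsigma(\nu)$. Since $h$ has degree at most $J<\rho$, the definition of $\varsigma(\nu)$ and \eqref{eq:B} give
\begin{equation}\label{eq:sign}
\eta^{-1}\big(h(t)+B_\eta t^\rho\big)>0\quad\text{for small }t>0 .
\end{equation}
From now on constants may depend on $\eta$. Let $\lambda_i=(c_it)^{1/a}$, and
\[
U_t=\sum_{j=1}^Jt^ju_j+t^\rho v-\eta\sum_i\zeta_i\lambda_i^{a\rho+\epsilon}r^{\gamma^--\epsilon}.
\]
We consider $U_t$ on the region where $r\geq\Lambda\lambda_i$ near each $z_i$. We will choose $\Lambda$ large, and then $t_0$ small. On this region $\omega\leq C/\Lambda$.

The last two terms of $U_t$ are $O(r\omega^{a\rho})$. By \eqref{eq:calF} they change $\cM$ by their image under $\cL$, up to an error $O(r^{-1}\omega^{a\rho+a})$. Note that $r^{-1}\omega^{a\rho}=t^\rho r^{\gamma^--2}$. Using \eqref{eq:LC}, \eqref{eq:formal}, \eqref{eq:v} and our choice of $\epsilon$, we obtain
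\begin{multline*}
-\eta^{-1}\cM(U_t)=\eta^{-1}\big(h(t)+B_\eta t^\rho\big)\chi\\
+t^\rho r^{\gamma^--2}\Big[\big(1+O(t^{\epsilon/a})\big)r^\epsilon+\sum_ic_i'\zeta_i\,\omega^\epsilon+O(\omega^{2\epsilon})\Big],
\end{multline*}
with constants $c_i'>0$. Where some $\zeta_i=1$, the last error is absorbed by $c_i'\omega^\epsilon$ once $\Lambda$ is large. Elsewhere $r$ is bounded below, and it is absorbed by $r^\epsilon$ once $t$ is small. Together with \eqref{eq:sign} this shows that $\eta\cM(U_t)<0$.

Both $U_t$ and $t\partial_tU_t$ equal $t\phi$ times a function that is uniformly close to $1$, if $\Lambda$ is large and $t$ is small. Near $z_i$ this is because the other terms are smaller by a positive power of $\omega$. Near $\Gamma$ it is because they vanish on $\Gamma$ and are $o(t)$ in $C^1$, while $\phi$ has nonzero normal derivative. So the graphs of $U_t$ lie on the positive side of $M$ and move with positive speed.

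We increase $\Lambda$ so that $S_i^\eta$ is the graph of $\hat u_i$ for $r\geq\Lambda$, and rescale the normal coordinates at $z_i$ by $\lambda_i^{-1}$. As $t\to0$ the metric converges smoothly to the Euclidean one on compact sets. By Lemma~\ref{lem:formal} and \eqref{eq:v}, on $\Lambda\leq r\leq4\Lambda$ the rescaled graph of $U_t$ is the graph over $\C_i$ of $\hat u_i+O(\lambda_i^\epsilon)$. The same bound holds for $t\partial_t$ of the error, since on each of its terms $t\partial_t$ acts as a combination of the identity and $r\partial_r$.

We define $M_t$ to be $\lambda_iS_i^\eta$ for $r\leq2\Lambda\lambda_i$, and the graph of $U_t$ outside of the regions $r\leq3\Lambda\lambda_i$. In between we interpolate the two graphs over $\C_i$ with a fixed cutoff function of $r/\lambda_i$. On the compact set $r\leq4\Lambda$ the rescaled $M_t$ converges smoothly to $S_i^\eta$, and its normal speed, multiplied by $t/\lambda_i$, converges to $a^{-1}X\cdot\nu$. By Lemma~\ref{lem:model} the inequalities in (2) hold there for small $t$. The rescaled $M$ converges to $\C_i$, so $M_t$ stays on the positive side of $M$ there as well. This proves (1) and (2). Positivity of the speed makes the regions $K_t$ nested, and the rest of (3) is clear from the construction.
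\end{proof}

\section{Proofs of the main results}

\subsection{Local uniqueness}
We first show that barriers with the mean convex sign give uniqueness.

\begin{lemma}\label{lem:slide}
If $\varsigma(\nu)$ and $\varsigma(-\nu)$ are both defined and equal to $+1$, then $M$ is locally unique.
\end{lemma}

\begin{proof}
Let $M_t^\pm$ and $K_t^\pm$ be given by Proposition~\ref{prop:barrier} for the two sides of $M$. Suppose that $V_k\to M$ are minimal hypersurfaces with boundary $\Gamma$. By the monotonicity formula their supports converge to $M$ away from $\Gamma$. By Allard's interior and boundary regularity theorems \cite{All72,All75}, near $\Gamma$ they are graphs over $M$ of smooth functions $w_k$, which vanish on $\Gamma$ and tend to zero in $C^1$. The set $K_{t_0}^+\cup K_{t_0}^-$ is a neighborhood of $M\setminus\Gamma$, and opens at a positive angle along $\Gamma$. So it contains $\operatorname{spt}V_k$ for large $k$.

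Fix such a $k$, and let $t$ be the infimum of those $t'$ for which $\operatorname{spt}V_k\subset K_{t'}^+\cup K_{t_0}^-$. Suppose that $t>0$. The mean curvature vector of $M_t^+$ points strictly into $K_t^+$. So by the maximum principle for stationary varifolds (Solomon-White~\cite{SW}, White~\cite{White}), $\operatorname{spt}V_k$ does not meet $M_t^+\setminus\Gamma$. Near $\Gamma$ we have $w_k\leq U_t$ and $\cM(w_k)=0>\cM(U_t)$. By the Hopf lemma $U_t-w_k$ has positive inward derivative along $\Gamma$. We can therefore decrease $t$, which is a contradiction.

Thus $t=0$, and repeating the argument on the other side gives $\operatorname{spt}V_k\subset M$. By the constancy theorem $V_k$ is an integer multiple of $M$, and the multiple is one for large $k$.
\end{proof}

We can now prove a criterion that applies to all quadratic cones.

\begin{theorem}\label{thm:general}
Let $M$ be area-minimizing with quadratic singularities. If $M$ is nondegenerate, or if the sums $D(\nu)$ and $D(-\nu)$ in \eqref{eq:D} are both nonzero, then $M$ is locally unique.
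\end{theorem}

\begin{proof}
Under either hypothesis the signs $\varsigma(\pm\nu)$ are defined. Suppose that one of them is $-1$. The corresponding $M_t$ have $H>0$ and positive normal speed, so their area is strictly decreasing in $t$. By Proposition~\ref{prop:barrier}(3), they then have smaller area than $M$. They are also homologous to $M$ and arbitrarily close to it, which contradicts minimality. So both signs are $+1$, and Lemma~\ref{lem:slide} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The two sides of a Simons cone are congruent, so for either choice of normal $b_i=b(p,p)$ for all $i$. Hence
\[
D(\pm\nu)=b(p,p)\sum_i|\Sigma_i|c_i^{\rho+1}.
\]
This is nonzero by Proposition~\ref{prop:b} and Lemma~\ref{lem:linear}, and Theorem~\ref{thm:general} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eight}, (1) and (2)]
For $n=7$ we have $J=1$. So $h(t)=t$ if $M$ is nondegenerate, and $h\equiv0$ otherwise. In case (1), Proposition~\ref{prop:b8} gives $D(\pm\nu)<0$. Thus $\varsigma(\pm\nu)=+1$, and we can use Lemma~\ref{lem:slide}. In case (2), Proposition~\ref{prop:b8} gives $D(\nu)>0$ for one choice of $\nu$. If $M$ were degenerate, then $\varsigma(\nu)=-1$, and we saw above that this contradicts minimality. So $M$ is nondegenerate, and Theorem~\ref{thm:general} applies.
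\end{proof}

\subsection{Finiteness}
It remains to deal with the smooth minimizers, for which we follow Tomi~\cite{Tomi} and Morgan~\cite{Morgan}.

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Let $\mathcal P$ be the set of area-minimizing integral currents with boundary $\Gamma$. It is compact in the flat topology, and convergence in $\mathcal P$ implies convergence as varifolds. Since $\Gamma$ is connected, Hardt-Simon's boundary regularity theorem \cite{HS79} shows that near $\Gamma$ each element of $\mathcal P$ is a smooth hypersurface with boundary, of multiplicity one. Its regular part is connected, since a component not meeting $\Gamma$ would be a cycle and could be discarded. A singular point with a Simons tangent cone is isolated \cite{AA,Simon}. So Theorem~\ref{thm:main} applies to each singular element of $\mathcal P$, and shows that it is an isolated point of $\mathcal P$.

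Suppose that $\mathcal P$ is infinite. The set $\mathcal P'$ of its accumulation points is then nonempty and compact, and it consists of smooth hypersurfaces. Choose $M\in\mathcal P'$ maximizing the continuous function
\[
\mathcal V(M)=\frac1{n+1}\int_MX\cdot\nu .
\]
Lemma~\ref{lem:linear} also holds for the smooth stable hypersurface $M$. So the real analytic map
\[
C^{2,\alpha}_0(M)\times\R\to C^{0,\alpha}(M),\qquad (u,h)\mapsto\cM(u)+h\chi,
\]
has surjective derivative at the origin, with kernel spanned by $(\phi,h_1)$. Its zero set near the origin is an analytic curve $(u(t),h(t))$, $|t|<\delta$, with $u'(0)=\phi$.

By Allard's theorems and the Schauder estimates, elements of $\mathcal P$ close to $M$ are graphs of functions that are small in $C^{2,\alpha}$. So the zeros of $h$ accumulate at $t=0$, and $h\equiv0$. The graphs of the $u(t)$ are therefore all minimal. They have the same area as $M$, and so they all lie in $\mathcal P'$. But the derivative of $\mathcal V$ along this curve at $t=0$ is $\int_M\phi>0$, contradicting the choice of $M$.
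\end{proof}

The same proof gives the last statement of Theorem~\ref{thm:eight}, since the minimizers in part (2) of that theorem are also isolated in $\mathcal P$.

\end{document}
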